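\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\CF}{C_{\rm CF}}
\newcommand{\Rc}{R_{\rm crit}}

\title{The Capacity of Cover's Relay Channel\\ at High Relay Rates and for Weak Relays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the capacity of Cover's discrete memoryless relay channel in two regimes. For almost every channel with no more inputs than receiver outputs, and for every nondegenerate binary symmetric channel, compress-and-forward is exactly optimal above a relay rate that is strictly smaller than Cover's critical rate. For binary-input channels with positive transition probabilities and a sufficiently noisy relay observation, it is optimal at every relay rate, so the whole capacity curve is known. Both results follow from one tensorization inequality. Its proof refines an arbitrary relay message by an optimal rate-distortion code, compares each resulting cell with a product measure, and pays for the refinement by a soft minoration that is linear in the divergence.
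\end{abstract}

\section{Introduction}
The capacity of the relay channel is one of the oldest questions of network information theory \cite{ceg}. Cover \cite{cover} singled out the case where the relay and the receiver observe the input through independent noises and are joined by a noiseless link of rate $R_0$. As a first step toward the capacity $C(R_0)$, he asked for the least rate $\Rc$ at which $C(R_0)=C(\infty)$.

That question was answered for Gaussian channels by Wu, Barnes and \"Ozg\"ur \cite{wbo}, for binary symmetric channels in \cite{bwo}, for general symmetric discrete channels and a class of asymmetric ones by Liu \cite{liu}, and for channels whose direct link has full rank by El Gamal, Gohari and Nair \cite{egn}. These works locate the point where the curve $C(\cdot)$ becomes flat. To its left they give upper bounds that do not meet the known achievable rates. The exact capacity theorems that we know of rest either on tightness of the cut-set bound, as in \cite{ceg,coverkim,kim}, or on special structure, as for the modulo-sum channels of \cite{ary}, where the relay observes only noise. A general formula proposed in \cite{ponniah} was disproved in \cite{shiu}.

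In this paper we compute the curve itself. Theorem~\ref{thm_high} shows that for almost every channel with $2\le|\X|\le|\Y|$, the capacity equals the compress-and-forward rate on an interval extending strictly to the left of $\Rc$. To our knowledge this is the first open set of discrete relay channels on which the capacity is known and lies below the cut-set bound. Theorem~\ref{thm_weak} gives the capacity at \emph{all} $R_0$ for weak relays with binary input, and more generally for weak relay channels of rank two. The statements are in Section~\ref{sec_results}. We first describe the three ideas in the proof.

\subsection{From a Relay Message to Pure Cells}
A supporting line of $C(\cdot)$ with slope $\mu$ corresponds to maximizing
\begin{equation}\label{e_J}
\J(X^n,V):=I(X^n;V,Y^n)-\mu I(V;Z^n|Y^n)
\end{equation}
over the input $X^n$ and the relay message $V$. In both of our regimes $\mu$ is small, and we show that the maximum is additive in $n$.

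The conditional law given $V$ can be far from a product measure even for optimal schemes, because binning merges many quantization cells. We undo this by appending to $V$ an optimal rate-distortion description $K$ of the relay observation $Z^n$. By optimality, each cell $\{V=v,K=k\}$ is \emph{pure}: a little more information about $Z^n$ cannot move its marginals much. Decompositions into nearly product measures at small entropy cost are known from \cite{austin,eldan,em}. An exact capacity theorem needs, in addition, that every error be a small multiple of the suboptimality of the code, however small that is.

\subsection{From Pure Cells to Product Measures}
We insert an intermediate output $U^n$ between $X^n$ and $Z^n$, in the spirit of the auxiliary receivers of Gohari and Nair \cite{gn}. Given a cell and all $U_j$ with $j\ne i$, the law of $(X_i,Z_i)$ has the form $a(x)P_{Z|X}(z|x)b(z)$. This is the rectangle property familiar from interactive communication \cite{kaspi}. It shows that the gain of a code over compress-and-forward is essentially bilinear in the fluctuations of $a$ and $b$. The fluctuations of $a$ are visible to the receiver, and so they cost rate. Those of $b$ are much smaller, by purity (Section~\ref{sec_cells}).

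\subsection{Paying for the Refinement}
Appending $K$ costs $\mu I(K;Z^n|X^n,V)$. Liu \cite{liu} bounded such residual uncertainty by reading a divergence as the soft-max of a process driven by the noise of the receiver. His minoration loses a power of the divergence. We show that for an optimal rate-distortion code the minoration is \emph{linear}, so that the cost is absorbed when $\mu$ is small (Section~\ref{sec_soft}). Here we use the coupling view of the soft-max from \cite{bai,liu23}. For related uses of rate-distortion functions and posterior self-couplings in the study of suprema, see \cite{liu26,lz}.

\section{Preliminary}
\subsection{Tilting}
All channel alphabets are finite, logarithms are natural, and $\|\cdot\|$ is the Euclidean norm. We write $e_z$ for the point mass at $z$, and $F_{-i}$, $F_{<i}$, $F_{>i}$ for the indicated parts of a sequence $F^n$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the parameter $\Gamma$ of Definition~\ref{def_reg}.

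For a probability vector $r$ put $\epsilon(r):=1-\max_zr(z)\le1-\|r\|^2$. For weights $w\asymp1$, let $r^w$ be the probability vector proportional to $r(z)w(z)$. Then
\begin{equation}\label{e_tilt}
\|r^w-s^w\|\asymp\|r-s\|,\qquad
\|r^w-r\|\lesssim\epsilon(r)\,(\max w-\min w).
\end{equation}
The first relation holds because tilting by $w$ and by $1/w$ are inverse Lipschitz maps. The second follows from $r(z)(1-r(z))\le\epsilon(r)$.

\subsection{Information Measures}
We use the bounds $\frac12\|P-Q\|^2\le D(P\|Q)\le\sum(P-Q)^2/Q$. A channel with entries at least $1/\Gamma$ is a mixture with a constant channel, so it contracts relative entropy by the factor $1-1/\Gamma$.

Given a law $P$ and a reference law $\bar P$ that is a product over $i=1,\dots,n$, write
\[
\D(F|G):=\E_P\log\frac{P(F|G)}{\bar P(F|G)}.
\]
Side information $W$ is taken to be independent of everything else under $\bar P$. The chain rule and convexity of relative entropy give
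\begin{equation}\label{e_sandwich}
\sum_i\D(F_i|G^n,W)\le\D(F^n|G^n,W)\le\sum_i\D(F_i|F_{-i},G^n,W).
\end{equation}

Finally, let $w$ be a bounded random vector and $W_t=\sqrt t\,w+G$, with $G$ an independent standard Gaussian vector. The formula of Guo, Shamai and Verd\'u \cite{gsv} states that
\begin{equation}\label{e_immse}
I(w;W_t)=\frac12\int_0^t\E\|w-\E[w|W_s]\|^2\,ds .
\end{equation}

\section{From Cover's Problem to Tensorization}
\subsection{Relay Channel and Compress-and-Forward}
Fix channels $A=P_{Y|X}$ and $B=P_{Z|X}$ with $|\Z|\ge2$. A uniform message of rate $R$ is encoded as $X^n$. Given $X^n$, the outputs $Y^n$ and $Z^n$ are produced independently by the memoryless channels $A$ and $B$. The relay sends a function $V$ of $Z^n$ with at most $e^{nR_0}$ values, and the receiver decodes from $(V,Y^n)$. The capacity $C(R_0)$ is the supremum of the rates $R$ attainable with vanishing error probability. In particular $C(0)=\max I(X;Y)$ and $C(\infty)=\max I(X;Y,Z)$.

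Compress-and-forward \cite{ceg}, \cite[Proposition~3]{kim} shows that $C(R_0)\ge\CF(R_0)$, where
\begin{equation}\label{e_cf}
\CF(R_0):=\max_{P_X,\,P_{\hat Z|Z}}\{I(X;Y,\hat Z)\colon I(\hat Z;Z|Y)\le R_0\}.
\end{equation}
By Carath\'eodory's theorem it suffices to let $\hat Z$ take $|\Z|+2$ values. Hence the attainable pairs of mutual informations in \eqref{e_cf} form a compact set.

\subsection{Capacity Theorems}\label{sec_results}
We assume that $A$ has positive entries and linearly independent rows. The inputs achieving $C(0)$ and $C(\infty)$ are then unique.

\begin{thm}\label{thm_high}
Suppose that $B$ has positive entries, and that under the input achieving $C(\infty)$ the laws $P_{Y|Z=z}$, $z\in\Z$, are distinct. Then there is $R^*<\Rc$ such that
\[
C(R_0)=\CF(R_0)\qquad\text{for all }R_0\ge R^*.
\]
\end{thm}

If $|\X|\ge2$, the laws $P_{Y|Z=z}$ are distinct as soon as no $2\times2$ minor of $B$ vanishes. So for $2\le|\X|\le|\Y|$ the hypotheses hold on an open set of full measure, both among all pairs $(A,B)$ and in Cover's symmetric class $A=B$. Under these hypotheses $\Rc=H(Z|Y)$ \cite[Theorem~2]{liu}, whereas the cut-set bound equals $C(\infty)$ already at the smaller rate $I(X;Z|Y)$. The capacity found here is therefore strictly below the cut-set bound just to the left of $\Rc$.

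\begin{thm}\label{thm_weak}
Let
\begin{equation}\label{e_weak}
B(z|x)=\nu_0(z)\bigl(1+\beta\,\phi_0(x)m_0(z)\bigr),
\end{equation}
where $\nu_0$ is a positive probability vector, $m_0$ is injective with $\nu_0$-mean zero, and $\phi_0$ is not constant on the support of the input achieving $C(0)$. Then for all sufficiently small $\beta>0$,
\[
C(R_0)=\CF(R_0)\qquad\text{for all }R_0\ge0.
\]
\end{thm}

Every nontrivial binary-input channel has the form \eqref{e_weak} once outputs with proportional columns are merged. Decreasing $\beta$ amounts to replacing the output by pure noise with increasing probability.

\begin{example}\label{ex_bsc}
Let $A$ and $B$ be binary symmetric with crossover probabilities $\delta_1,\delta_2\in(0,\frac12)$. Write ${\rm H}$ for the binary entropy and $*$ for binary convolution. There is $q_0>0$ such that for all $q\in[0,q_0]$,
\[
C\bigl({\rm H}(\delta_1*\delta_2*q)-{\rm H}(q)\bigr)
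=\log2+{\rm H}(\delta_1*\delta_2*q)-{\rm H}(\delta_1)-{\rm H}(\delta_2*q).
\]
If $\delta_2$ is close enough to $\frac12$, depending on $\delta_1$, one can take $q_0=\frac12$.
\end{example}
The example is verified in Appendix~\ref{app_bsc}.

\begin{rem}
Some restriction on the rate or on the relay is necessary. If $I(X;Z)>I(X;Y)$ under the input achieving $C(0)$, decode-and-forward attains $C(0)+R_0$ for small $R_0>0$ \cite{kim}, and compress-and-forward cannot do so for positive channels. Our thresholds $R^*$ and $\beta$ come from unoptimized constants and compactness. We do not determine the largest range in which compress-and-forward is optimal.
\end{rem}

\subsection{The Single-Letter Optimizer}
Fix $\mu\in(0,1)$. In \eqref{e_J} we allow any law of $X^n$ and any finite-valued $V$ generated from $Z^n$, possibly at random. Since $V-Z^n-X^n-Y^n$ is a Markov chain,
\begin{equation}\label{e_J2}
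\J(X^n,V)=I(X^n;Y^n)+I(V;X^n)-(1-\mu)I(V;Y^n)-\mu I(V;Z^n).
\end{equation}
Let $J(\mu)$ be the maximum for $n=1$, and fix a maximizer $(p,P_{\hat Z|Z})$. Put $Q(x,y,z):=p(x)A(y|x)B(z|x)$ and $\nu:=Q_Z$. For a law $r$ on $\Z$ define
\[
b_r(z):=\frac{r(z)}{\nu(z)},\qquad b_r(x):=\sum_zB(z|x)b_r(z),\qquad b_r(y):=\sum_zQ(z|y)b_r(z),
\]
where the name of the argument indicates the function. Let $Q^r$ be $Q$ reweighted by $b_r(z)$, so that $Q^r_Z=r$. Conditional laws given $X=x$ are defined for every $x$, also when $p(x)=0$, by reweighting the channel by $b_r(z)/b_r(x)$. Set
\[
f(r):=D(Q^r_X\|p)-(1-\mu)D(Q^r_Y\|Q_Y)-\mu D(r\|\nu).
\]
For $n=1$ and input $p$, \eqref{e_J2} equals $I(X;Y)+\E f(\br)$, where the posterior $\br=P_{Z|V}$ can have any finitely supported distribution with mean $\nu$. Let $\omega\in\mathbb R^{\Z}$ support the concave envelope of $f$ at $\nu$. Then the \emph{gap}
\[
g(r):=\langle\omega,r\rangle-f(r)
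\]
is nonnegative, and it vanishes at the posteriors of every maximizer with input $p$. The effect of perturbing the input is described by
\begin{gather*}
h_r(x):=\log b_r(x)-(1-\mu)\sum_yA(y|x)\log b_r(y),\qquad
\tilde h_r(x,z):=h_r(x)-\sum_{x'}Q(x'|z)h_r(x'),\\
\Phi(r)(x):=\sum_zB(z|x)b_r(z)\tilde h_r(x,z).
\end{gather*}
Note that $\Phi(r)\in p^\perp\subseteq\mathbb R^{\X}$.

\begin{defn}\label{def_reg}
These data are $\Gamma$-regular at scale $\beta\in(0,1]$ if the following hold.
\begin{itemize}
\item[(R0)] All entries of $A$ and $B$ are at least $1/\Gamma$, $\|aA\|\ge\|a\|/\Gamma$ for all $a\in\mathbb R^{\X}$, and $|B(z|x)-B(z|x')|\le\beta$ for all $x,x',z$.
\item[(R1)] $\beta^2\|r-s\|^2\le\Gamma\bigl(\|Q^r_Y-Q^s_Y\|^2+g(r)+g(s)\bigr)$ for all laws $r,s$.
\item[(R2)] There is a linear map $\ell\colon\mathbb R^{\Z}\to p^\perp$ of norm at most $\Gamma\beta$ such that for all laws $r$,
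\[
\|\Phi(r)-\ell(r)\|^2\le\Gamma\bigl(\beta^2\epsilon(r)+\mu\bigr)g(r).
\]
\end{itemize}
\end{defn}
Condition (R0) also bounds the three alphabet sizes by $\Gamma$. The main inequality of the paper is the following.

\begin{thm}\label{thm_tensor}
For every $\Gamma$ there are $\mu_0,c>0$ with the following property. If $\mu\le\mu_0$ and the data are $\Gamma$-regular at some scale, then for all $n$, $X^n$ and $V$,
\begin{equation}\label{e_tensor}
\J(X^n,V)\le nJ(\mu)-c\sum_{i=1}^n\|P_{X_i}-p\|^2 .
\end{equation}
\end{thm}
\begin{proof}
In Sections~\ref{sec_cells} and~\ref{sec_soft} we construct a variable $K$ generated from $(V,Z^n)$, a function $S\ge0$ of $(V,K)$, and a constant $L=L(\Gamma)$ such that
\begin{align*}
\textstyle\sum_i\|P_{X_i}-p\|^2&\lesssim\E S&&\text{(Lemma~\ref{lem_Na})},\\
\J(X^n,(V,K))&\le nJ(\mu)-\tfrac12\E S&&\text{(Lemma~\ref{lem_refined})},\\
I(K;Z^n|X^n,V)&\lesssim L\bigl(I(K;X^n|Y^n,V)+\E S\bigr)&&\text{(Lemma~\ref{lem_soft})}.
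\end{align*}
By the chain rule,
\[
\J(X^n,V)=\J(X^n,(V,K))+\mu I(K;Z^n|X^n,V)-(1-\mu)I(K;X^n|Y^n,V).
\]
If $\mu L$ is small enough, the right side is at most $nJ(\mu)-\frac14\E S$.
\end{proof}

Regularity is a finite-dimensional question. The next proposition is proved in Appendices~\ref{app_a} and~\ref{app_b}.

\begin{prop}\label{prop_reg}
Assume (R0) and
\begin{equation}\label{e_sep}
\|Q_{Y|Z=z}-Q_{Y|Z=z'}\|\ge\beta/\Gamma\qquad(z\ne z').
\end{equation}
\begin{itemize}
\item[(a)] There are $t_0,\Gamma'>0$ depending only on $\Gamma$ such that the data are $\Gamma'$-regular whenever $\mu\le t_0\beta^2$.
\item[(b)] For each $t_1$ there are $\beta_0,\Gamma'>0$ depending only on $(\Gamma,t_1)$ such that the data are $\Gamma'$-regular whenever $B$ has rank two, $\beta\le\beta_0$ and $\mu\le t_1\beta^2$.
\end{itemize}
In both cases $g$ has at most $|\Z|$ zeros.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm_high} and~\ref{thm_weak}]
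Suppose first that \eqref{e_tensor} holds for every $\mu\in(0,\mu_1]$. Let $\mathcal I_\mu$ be the set of values of $I(\hat Z;Z|Y)$ at the maximizers for $\mu$. We claim that
\begin{equation}\label{e_claim}
C=\CF\ \text{ on }[R^*,\infty)\ \text{ for every }R^*\in\mathcal I_{\mu_1}.
\end{equation}
Fano's inequality and $I(V;Z^n|Y^n)\le nR_0$ give $C(R_0)\le J(\mu)+\mu R_0$. For $R_0\in\mathcal I_\mu$, compress-and-forward attains this bound. By \eqref{e_tensor} with $n=1$, all maximizers for $\mu$ have the same input. They can therefore be mixed, with the mixing variable included in $\hat Z$. So $\mathcal I_\mu$ is a compact interval, equal to minus the subdifferential of the convex function $J$ at $\mu$. These intervals cover $[R^*,R_1)$, where $R_1:=-J'(0+)$. For $R_0\ge R_1$ every maximizer is feasible in \eqref{e_cf}, so $\CF(R_0)\ge J(0+)=C(\infty)$. This proves \eqref{e_claim}.

For Theorem~\ref{thm_high} take $\beta=1$. Under $p$ we have $I(X;Y,Z)\ge J(\mu)\ge C(\infty)-\mu\log|\Z|$, so $p$ tends to the input achieving $C(\infty)$ as $\mu\to0$. Thus (R0) and \eqref{e_sep} hold with one $\Gamma$ for all small $\mu$. Proposition~\ref{prop_reg}(a) and Theorem~\ref{thm_tensor} give \eqref{e_claim} for some $\mu_1>0$. Each optimal posterior $r$ has full support (Lemma~\ref{lem_kkt}), so under $Q^r$,
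\[
I(X;Z|Y)=I(X;Z)-I(Y;Z)\gtrsim I(Y;Z)>0.
\]
Hence $C(R^*)<C(\infty)$. As $\CF$ is upper semicontinuous, $R^*<\Rc$.

For Theorem~\ref{thm_weak}, rescale $\beta$ so that $|\phi_0|,|m_0|\le\frac12$. Under $p$ we have $I(X;Y)+I(X;Z)\ge J(\mu)\ge C(0)$. So $p$ tends to the input achieving $C(0)$ as $\beta\to0$, uniformly in $\mu$. Also
\[
Q(x|z)-Q(x|z')=\beta\bigl(m_0(z)-m_0(z')\bigr)\,p(x)\bigl(\phi_0(x)-\langle p,\phi_0\rangle\bigr)+O(\beta^2).
\]
Thus (R0) and \eqref{e_sep} hold with one $\Gamma$ for all small $\beta$ and all $\mu$. Since $D(Q^r_X\|p)\lesssim\beta^2\|r-\nu\|^2$, there is $t_1=t_1(\Gamma)$ such that $f\le0$ at $\mu_1:=t_1\beta^2$. A constant $\hat Z$ is then optimal, so $0\in\mathcal I_{\mu_1}$. For small $\beta$, Proposition~\ref{prop_reg}(b) and Theorem~\ref{thm_tensor} apply to every $\mu\le\mu_1$, and \eqref{e_claim} holds with $R^*=0$.
\end{proof}

Until the appendices we assume $\Gamma$-regularity. We record two consequences. Define $\lambda(x,z)$ by $\ell(r)(x)=\sum_zB(z|x)b_r(z)\lambda(x,z)$. Then $\lambda=O(\beta)$, and $\sum_xp(x)B(z|x)\lambda(x,z)=0$ for each $z$. The function $\tilde h_r$ has the same two properties.

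\begin{lem}\label{lem_kkt}
The zeros of $g$ have full support. Moreover, for every $x$,
\[
D(A(\cdot|x)\|Q_Y)+\sum_zB(z|x)\bigl(\omega(z)+\lambda(x,z)\bigr)\le J(\mu).
\]
\end{lem}
\begin{proof}
The function $g\ge0$ is $\mu\sum_z r(z)\log r(z)$ plus a smooth function. Its inward derivative at the boundary is $-\infty$, so its zeros are interior. At a zero $r$, differentiation shows that $\sum_xQ(x|z)h_r(x)-\mu\log b_r(z)-\omega(z)$ does not depend on $z$. Its $r$-average is $-g(r)=0$. Therefore
\[
h_r(x)-\mu\log b_r(z)=\tilde h_r(x,z)+\omega(z).
\]
Let $\br=P_{Z|\hat Z}$ be the optimal posterior. Move the input from $p$ toward $e_x$, keeping $P_{\hat Z|Z}$ fixed. The first-order condition for \eqref{e_J2} is
\[
D(A(\cdot|x)\|Q_Y)+\E\sum_zB(z|x)b_{\br}(z)\bigl(h_{\br}(x)-\mu\log b_{\br}(z)\bigr)\le J(\mu).
\]
The expectation equals $\E\Phi(\br)(x)+\sum_zB(z|x)\omega(z)$. By (R2), $\E\Phi(\br)=\E\ell(\br)=\ell(\nu)$, which gives the claim.
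\end{proof}

\begin{lem}\label{lem_split}
If $\br$ is a random law on $\Z$ with mean $r$, then
$\beta^2\E\|\br-r\|^2\lesssim g(r)+\mu\,\E D(\br\|r)$.
\end{lem}
\begin{proof}
Put $I_X:=\E D(Q^{\br}_X\|Q^r_X)$ and $I_Y:=\E D(Q^{\br}_Y\|Q^r_Y)$. By the definition of $g$,
\[
g(r)+\mu\,\E D(\br\|r)=\E g(\br)+I_X-(1-\mu)I_Y .
\]
Since $A$ contracts relative entropy, $I_X-I_Y\gtrsim I_Y\gtrsim\E\|Q^{\br}_Y-Q^r_Y\|^2$. Now apply (R1).
\end{proof}

\section{Comparing Cells with Product Measures}\label{sec_cells}
We use a small number $\eta$, large numbers $M$ and $L$, and the threshold $\mu_0$. They are chosen in this order, each depending only on $\Gamma$ and the previous ones. In particular $L\ge\eta^{-2}$ and $\mu_0L\le1$. Implicit constants do not depend on these four numbers, nor on $\beta$ or $n$.

\subsection{An Intermediate Output}
Put $\rho:=\beta/(\beta+\eta)$, so that $\rho\le\beta/\eta$ and $1-\rho\ge\eta/2$. For $u,z\in\Z$ let
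\[
B_1(u|x):=\nu(u)+\frac{B(u|x)-\nu(u)}{\rho},\qquad
B_2(z|u):=\rho1_{z=u}+(1-\rho)\nu(z).
\]
Then $|B_1-B|\le\eta$, so $B_1$ is a channel with entries $\asymp1$. Its composition with $B_2$ is $B$. We generate $Z^n$ through $X^n\to U^n\to Z^n$, and we extend $Q$, $Q^r$ and $b_r$ to include $U$. Then
\begin{equation}\label{e_QU}
Q_{U|Z}=B_2,\qquad Q^r_U=\rho r+(1-\rho)\nu\gtrsim\eta .
\end{equation}
The law of $U$ given $(X,Z)$ satisfies
\begin{equation}\label{e_gamma}
\frac{B_1(u|x)B_2(z|u)}{B(z|x)}=B_2(u|z)+O(\eta).
\end{equation}
Indeed, for $u\ne z$ the left side is $(1-\rho)(\nu(u)+O(\beta+\eta))$, and $(1-\rho)(\beta+\eta)=\eta$. The case $u=z$ follows by summing over $u$.

\subsection{Pure Cells}
Conditionally on each value of $V$, choose $P_{K|Z^n}$ to minimize
\begin{equation}\label{e_rd}
I(K;Z^n)+L\beta^2\sum_i\E\|e_{Z_i}-P_{Z_i|K}\|^2 .
\end{equation}
This is the expectation of a continuous function of the posterior $P_{Z^n|K}$. By Carath\'eodory's theorem, a finite-valued $K$ attains the minimum over all random variables.

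A \emph{cell} is an event $\{V=v,K=k\}$ of positive probability. Until Section~\ref{sec_refined} we fix a cell, and all probabilities, expectations and information measures are conditional on it unless we say otherwise. Let $r_i:=P_{Z_i}$. Splitting the cell cannot decrease \eqref{e_rd}. So every $W$ generated from $Z^n$ satisfies the \emph{purity} inequality
\begin{equation}\label{e_pure}
L\beta^2\sum_i\E\|P_{Z_i|W}-r_i\|^2\le I(W;Z^n).
\end{equation}
Taking $W=Z_i$ gives
\begin{equation}\label{e_eps}
\beta^2\epsilon(r_i)\lesssim1/L\le\eta^2 .
\end{equation}
We use the reference law $\bar P:=\prod_iQ^{r_i}$, and we define the \emph{slack}
\[
S:=\D(Y^n)+\mu\D(Z^n)+\sum_ig(r_i).
\]

In the cell, the law of $(X^n,U^n,Z^n)$ is the original law multiplied by a function of $z^n$. Fixing $U_{-i}$ separates $x_j$ from $z_j$ for all $j\ne i$. Hence, given $U_{-i}$, the variables $X_{-i}-X_i-U_i-Z_i-Z_{-i}$ form a Markov chain, and
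\begin{equation}\label{e_rect}
P_{X_iU_iZ_i|U_{-i}}(x,u,z)\propto a_i(x)B_1(u|x)B_2(z|u)b_{s_i}(z)
\end{equation}
for probability vectors $a_i$ and $s_i$ that are functions of $U_{-i}$. Here $a_i$ is the law of $X_i$ given $U_{-i}$ \emph{before} conditioning on the cell. Put $r_i':=P_{Z_i|U_{-i}}$ and
\[
N_a:=\sum_i\E\|a_i-p\|^2,\qquad N_r:=\beta^2\sum_i\E\|r'_i-r_i\|^2,\qquad
N_s:=\beta^2\sum_i\E\|s_i-r_i\|^2,
\]
and let $T:=S+N_a$.

We need three consequences of \eqref{e_rect}. First,
\begin{equation}\label{e_givenX}
P_{U_iZ_i|X^n,U_{-i}}=Q^{s_i}_{UZ|X}(\cdot|X_i).
\end{equation}
Second, given $(Z^n,U_{-i})$ the law of $X_i$ is the tilt of $a_i$ by $B(Z_i|\cdot)$, while $Q_{X|Z}(\cdot|Z_i)$ is the same tilt of $p$. By \eqref{e_tilt}, \eqref{e_QU} and \eqref{e_gamma},
\begin{equation}\label{e_givenZ}
\|P_{U_i|Z^n,U_{-i}}-B_2(\cdot|Z_i)\|\lesssim\eta\|a_i-p\|.
\end{equation}
Third, $s_i$ is the tilt of $r_i'$ by $\nu/(a_iB)=1+O(\beta\|a_i-p\|)$. By \eqref{e_tilt}, we have $\|s_i-r_i\|\lesssim\|r_i'-r_i\|+\beta\epsilon(r_i)\|a_i-p\|$. So \eqref{e_eps} gives
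\begin{equation}\label{e_Ns}
N_s\lesssim N_r+\eta^4N_a .
\end{equation}

\subsection{The Quantity $N_r$}
Let $W$ be generated from $Z^n$. Given $(Z^n,W)$, draw $M$ independent sequences from $P_{U^n|Z^n}$, and let $\bU_i$ be the $M$-tuple of their $i$th coordinates. Under the reference law, $\bU_i$ has law $B_2(\cdot|Z_i)^{\otimes M}$ given $Z_i$. Put
\[
\G_i:=(W,\bU_{-i}),\qquad N(M,W):=\beta^2\sum_i\E\|P_{Z_i|\G_i}-r_i\|^2 .
\]
We write $\kappa$ for constants that may depend on $(\Gamma,\eta,M)$. It is essential that the first bound below does not involve $\kappa$.

\begin{lem}\label{lem_pred}
If $\mu_0$ is small enough, then
\[
N(M,W)\lesssim T+\mu I(W;Z^n),\qquad I(W;\bU^n)\le\kappa\bigl(T+\mu I(W;Z^n)\bigr).
\]
Moreover $N_r\lesssim T$ and $\D(U^n)\lesssim\eta N_a+\eta^{-3}N_r$.
\end{lem}
\begin{proof}
Let $a_i^j$ be the value of $a_i$ for the $j$th sequence. Apply \eqref{e_givenZ} to each sequence and average over $Z^n$. Since $B_2(\cdot|z)^{\otimes M}$ varies with $z$ by $O(M\rho)$,
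\[
\|P_{\bU_i|\G_i}-\bar P_{\bU_i}\|\lesssim\eta\sum_{j=1}^M\E\bigl[\|a_i^j-p\|\,\big|\,\G_i\bigr]+M\rho\,\|P_{Z_i|\G_i}-r_i\| .
\]
All entries of $\bar P_{\bU_i}$ are at least $(\eta/2\Gamma)^M$, and $\rho\le\beta/\eta$. Hence
\begin{equation}\label{e_UG}
\sum_i\D(\bU_i|\G_i)\le\kappa\bigl(N_a+N(M,W)\bigr).
\end{equation}
With one sequence and constant $W$, the same computation and \eqref{e_sandwich} give the stated bound on $\D(U^n)$. Similarly, \eqref{e_givenZ} and \eqref{e_sandwich} give $\D(U^n|Z^n)\lesssim\eta N_a$. Next,
\begin{align*}
\sum_iI(Z_i;\G_i)\le\sum_i\D(Z_i,\bU_i|\G_i)
&=\sum_i\D(\bU_i|\G_i)+\sum_i\D(Z_i|\bU^n,W)\\
&\le\sum_i\D(\bU_i|\G_i)+\D(Z^n,\bU^n|W),
\end{align*}
and the last term equals $\D(Z^n)+I(W;Z^n)+M\D(U^n|Z^n)$. Applying Lemma~\ref{lem_split} to each $P_{Z_i|\G_i}$, we obtain
\[
N(M,W)\lesssim S+\mu I(W;Z^n)+\mu\kappa\bigl(N_a+N(M,W)\bigr).
\]
For small $\mu_0\kappa$ this is the first claim. Taking $W$ constant gives $N_r\le N(M,W)\lesssim T$. The remaining claim follows from \eqref{e_UG}, since $I(W;\bU^n)\le\D(\bU^n|W)\le\sum_i\D(\bU_i|\G_i)$.
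\end{proof}

Purity improves the bound $N_r\lesssim T$ by an arbitrarily large factor.

\begin{lem}\label{lem_Nr}
If $M$ and then $L$ are large enough, $N_r\le\eta^4T$.
\end{lem}
\begin{proof}
Let $\zeta:=(\beta(e_{Z_i}-r_i))_{i\le n}$ and $\hat\zeta:=(\beta(r_i'-r_i))_{i\le n}$. The latter is a function of $U^n$. Let $\bar\zeta$ be its average over the $M$ sequences, and put $w:=\E[\hat\zeta|Z^n]$. Since $\hat\zeta_i=\E[\zeta_i|U_{-i}]$,
\[
\E\langle\bar\zeta,\zeta\rangle=N_r,\qquad\E\|w\|^2\le N_r,\qquad\E\|\bar\zeta-w\|^2\le N_r/M .
\]
Take $W:=\sqrt{L/2}\,w+G$ with independent standard Gaussian $G$, and let $\hat w:=\E[w|W]$. By \eqref{e_immse}, $I(W;Z^n)\le LN_r/4$. In particular $\mu I(W;Z^n)\lesssim T$. By \eqref{e_pure}, $\E\|\E[\zeta|W]\|^2\le N_r/4$, and so
\begin{equation}\label{e_half}
\E\langle\hat w,\zeta\rangle\le N_r/2 .
\end{equation}

On the other hand, $\hat w$ is close to $\bar\zeta$. Apply \eqref{e_immse} with and without conditioning on $\bU^n$. Without conditioning, the estimation error is nonincreasing in the signal strength. With conditioning, it is at most $\E\|\bar\zeta-w\|^2$. Hence
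\[
I(W;\bU^n)=I(w;W)-I(w;W|\bU^n)\ge\frac L4\Bigl(\E\|w-\hat w\|^2-\frac{N_r}M\Bigr).
\]
By Lemma~\ref{lem_pred}, it follows that $\E\|\bar\zeta-\hat w\|^2\lesssim(1/M+\kappa/L)T$.

The $i$th block of $\bar\zeta-\hat w$ is a function of $\G_i$. By \eqref{e_half} and the Cauchy--Schwarz inequality,
\[
\frac{N_r}2\le\sum_i\E\bigl\langle\bar\zeta_i-\hat w_i,\E[\zeta_i|\G_i]\bigr\rangle
\le\sqrt{\E\|\bar\zeta-\hat w\|^2\,N(M,W)}\lesssim T\sqrt{\frac1M+\frac\kappa L}.
\]
As $\kappa$ does not depend on $L$, the lemma follows.
\end{proof}

\subsection{The Quantity $N_a$}
We now use the rank assumption on $A$. The telescoping step below is the Csisz\'ar--K\"orner--Marton identity \cite{ck}, which also underlies \cite{egn}.

\begin{lem}\label{lem_Na}
If $\eta$ is small enough, then $N_a\lesssim S$ and $N_r+N_s\lesssim\eta^4S$. Consequently, without conditioning on a cell, $\sum_i\|P_{X_i}-p\|^2\lesssim\E S$.
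\end{lem}
\begin{proof}
Let $\tilde Y_i$ equal $Y_i$ with probability $\sigma$ and an erasure symbol otherwise, independently for each $i$, under both $P$ and $\bar P$. Put $O_i:=(U_i,\tilde Y_i)$ and $\F_i:=(O_{<i},Y_{>i})$. Replacing $Y_i$ by $O_i$ one coordinate at a time gives
\begin{equation}\label{e_tele}
\D(O^n)-\D(Y^n)=\sum_i\bigl[\D(O_i|\F_i)-\D(Y_i|\F_i)\bigr].
\end{equation}
Fix $i$ and write $r=r_i$. Let $\pi$ be the law of $(X_i,U_i,Y_i)$ given $\F_i$, so that $\pi(y|x,u)=A(y|x)$. Put
\[
\alpha:=\|\pi_X-Q^r_X\|,\qquad\delta^2:=\sum_x\pi(x)\|\pi_{U|X=x}-Q^r_{U|X=x}\|^2 .
\]
The kernel $Q^s(u|x)$ is proportional to $B_1(u|x)(\rho s(u)/\nu(u)+1-\rho)$, so it is $O(\rho)$-Lipschitz in $s$. By \eqref{e_givenX} and Jensen's inequality,
\[
\E\delta^2\lesssim\eta^{-2}\beta^2\,\E\|s_i-r_i\|^2 .
\]
By \eqref{e_tilt}, $Q^r_{Z|X=x}=r+O(\beta\epsilon(r))$. Together with \eqref{e_gamma} and \eqref{e_eps}, this gives
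\[
Q^r(u|x)=Q^r(u)+O\bigl(\eta+\rho\beta\epsilon(r)\bigr)=Q^r(u)+O(\eta).
\]
In particular $Q^r(u|x)\lesssim Q^r(u)$. It follows that
\[
|\pi(u)-Q^r(u)|\lesssim\eta\alpha+\delta,\qquad|\pi(u,y)-Q^r(u,y)|\lesssim Q^r(u)\alpha+\delta .
\]
Since $Q^r(u,y)\gtrsim Q^r(u)\gtrsim\eta$, we obtain
\[
\D(O_i|\F_i)=(1-\sigma)\D(U_i|\F_i)+\sigma\D(U_i,Y_i|\F_i)\lesssim(\eta+\sigma)\E\alpha^2+\eta^{-1}\E\delta^2 .
\]
By (R0), $\D(Y_i|\F_i)\gtrsim\E\alpha^2$. Choose a small $\sigma$ depending only on $\Gamma$. For small $\eta$, \eqref{e_tele} then gives $\D(O^n)\le\D(Y^n)+O(\eta^{-3}N_s)$.

Given $U^n$, the true and reference laws of $X_i$ are the tilts of $a_i$ and $p$ by $B_1(U_i|\cdot)$. So by \eqref{e_sandwich}, (R0) and \eqref{e_tilt},
\[
\D(O^n)\ge\D(\tilde Y^n|U^n)\ge\sigma\sum_i\D(Y_i|U^n)\gtrsim N_a .
\]
By \eqref{e_Ns} and Lemma~\ref{lem_Nr}, $N_s\lesssim\eta^4T$. Therefore $N_a\lesssim S+\eta(S+N_a)$. For small $\eta$ this gives $T\lesssim S$, which proves the first two claims. The last follows by averaging over the cells, because the unconditional mean of $a_i$ is $P_{X_i}$.
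\end{proof}

\subsection{The Refined Message}\label{sec_refined}
\begin{lem}\label{lem_refined}
If $\eta$ is small enough, $\J(X^n,(V,K))\le nJ(\mu)-\frac12\E S$.
\end{lem}
\begin{proof}
Put $V':=(V,K)$. The quantities $r_i$, $\D(\cdot)$ and $S$ are now functions of $V'$. For $F\in\{Y,U,Z\}$ let $d_F:=D(P_{F^n}\|Q_F^{\otimes n})$ be the unconditional divergence. Then
\begin{align*}
I(V';F^n)&=\E\sum_i\log b_{r_i}(F_i)+\E\,\D(F^n)-d_F,\\
I(X^n;Y^n)&=\E\sum_iD(A(\cdot|X_i)\|Q_Y)-d_Y,\\
I(V';U^n|X^n)&\ge\E\sum_i\bigl[\log b_{r_i}(U_i)-\log b_{r_i}(X_i)\bigr],
\end{align*}
where the inequality drops $\E\,\D(U^n|X^n)\ge0$. Also $I(V';X^n)=I(V';U^n)-I(V';U^n|X^n)$. Substitute these in \eqref{e_J2}. The terms $d_F$ contribute $-\mu d_Y-d_U+\mu d_Z$, which is nonpositive by data processing. Hence
\begin{align*}
\J(X^n,V')\le{}&\E\sum_i\bigl[D(A(\cdot|X_i)\|Q_Y)+h_{r_i}(X_i)-\mu D(r_i\|\nu)\bigr]\\
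&+\E\bigl[\D(U^n)-(1-\mu)\D(Y^n)-\mu\D(Z^n)\bigr].
\end{align*}
Since $Z_i$ has law $r_i$ given $V'$,
\[
\E\bigl[h_{r_i}(X_i)-\tilde h_{r_i}(X_i,Z_i)\,\big|\,V'\bigr]-\mu D(r_i\|\nu)=f(r_i)=\E[\omega(Z_i)|V']-g(r_i).
\]
Put $\chi_i:=\tilde h_{r_i}-\lambda$ and $\Lambda:=\sum_i\E[\chi_i(X_i,Z_i)|V']$. Unconditionally $P_{Z_i|X_i}=B$, so Lemma~\ref{lem_kkt} yields
\begin{equation}\label{e_almost}
\J(X^n,V')\le nJ(\mu)+\E\bigl[\Lambda+\D(U^n)-(1-\mu)S\bigr].
\end{equation}

Fix a cell. By Lemmas~\ref{lem_pred} and~\ref{lem_Na}, $\D(U^n)\lesssim\eta S$. By \eqref{e_rect},
\[
\E[\chi_i(X_i,Z_i)|U_{-i}]=\frac{\sum_{x,z}a_i(x)B(z|x)b_{s_i}(z)\chi_i(x,z)}{\sum_xa_i(x)b_{s_i}(x)} .
\]
The denominator is $\asymp1$. In the numerator we may replace $a_i$ by $a_i-p$, since $\sum_xp(x)B(z|x)\chi_i(x,z)=0$. As $\chi_i=O(\beta)$, the numerator equals
\[
\langle a_i-p,\Phi(r_i)-\ell(r_i)\rangle+O\bigl(\beta\|a_i-p\|\,\|s_i-r_i\|\bigr).
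\]
By (R2), \eqref{e_eps} and $\mu\le\eta^2$, we have $\sum_i\|\Phi(r_i)-\ell(r_i)\|^2\lesssim\eta^2S$. Therefore
\[
\Lambda\lesssim\sqrt{N_a}\,\sqrt{\eta^2S+N_s}\lesssim\eta S .
\]
For small $\eta$ the bracket in \eqref{e_almost} is at most $-S/2$.
\end{proof}

\section{A Linear Soft Minoration}\label{sec_soft}
It remains to bound the cost of appending $K$. We correlate a copy of the receiver's noise with $K$, without changing its law given $X^n$. The gain from this coupling is bounded by the slack. The same coupling then produces a competitor in \eqref{e_rd}.

\begin{lem}\label{lem_soft}
$I(K;Z^n|X^n,V)\lesssim L\bigl(I(K;X^n|Y^n,V)+\E S\bigr)$.
\end{lem}
\begin{proof}
We condition on a value of $V$ throughout, and write $r_i=r_i(K)$ and $\bar P(y^n|K):=\prod_iQ^{r_i}_Y(y_i)$. Put
\begin{equation}\label{e_loss}
\Delta:=I(K;X^n|Y^n)+\E\,\D(Y^n)=I(K;X^n)-H(Y^n)-\E\log\bar P(Y^n|K).
\end{equation}

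\emph{The coupling.} Let
\[
\xi_i(y):=\log b_{r_i}(y)-\sum_{y'}A(y'|X_i)\log b_{r_i}(y').
\]
We generate $\hat Y_1,\dots,\hat Y_n$ successively from $(X^n,K)$. Put $\tilde\xi_i(y):=\xi_i(y)-\E[\xi_i(y)|X^n,\hat Y_{<i}]$ and
\[
\mathbb P[\hat Y_i=y\,|\,X^n,Z^n,K,\hat Y_{<i}]:=A(y|X_i)\bigl(1+\theta\tilde\xi_i(y)\bigr).
\]
The function $\tilde\xi_i$ is $O(1)$ and has mean zero under $A(\cdot|X_i)$. So this is a probability law for a suitable $\theta=\theta(\Gamma)\in(0,\frac12]$. Averaging over $K$ shows that $(X^n,\hat Y^n)$ has the law of $(X^n,Y^n)$. With $\Sigma:=\sum_i\E\sum_yA(y|X_i)\tilde\xi_i(y)^2$, we have
\[
\E\log\bar P(\hat Y^n|K)-\E\log\bar P(Y^n|K)=\sum_i\E\xi_i(\hat Y_i)=\theta\Sigma,\qquad
I(K;\hat Y^n|X^n)\le\theta^2\Sigma .
\]
The inequality uses the chain rule and the $\chi^2$ bound. Moreover,
\[
H(Y^n)=I(K;\hat Y^n)+H(\hat Y^n|K)\le I(K;X^n)+\theta^2\Sigma-\E\log\bar P(\hat Y^n|K).
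\]
Substituting in \eqref{e_loss} gives $\Delta\ge(\theta-\theta^2)\Sigma$. Thus $\Sigma\lesssim\Delta$.

\emph{The competitor.} Given $(X^n,\hat Y^n)$, draw $K'$ from the conditional law of $K$, independently of $(K,Z^n)$. Then $K$ and $K'$ are exchangeable given $X^n$, and
\begin{equation}\label{e_rate}
I(K';Z^n)\le I(K;X^n,\hat Y^n)\le I(K;X^n)+\Sigma .
\end{equation}
Write $\hat r_i:=r_i(K')$. Further conditioning reduces the expected variance, so
\[
\sum_{i,y}\E\operatorname{Var}(\xi_i(y)|X^n,\hat Y^n)\lesssim\Sigma .
\]
As $Q^{r_i}_Y\propto Q_Ye^{\xi_i}$, this gives $\sum_i\E\|Q^{r_i}_Y-Q^{\hat r_i}_Y\|^2\lesssim\Sigma$. By (R1),
\begin{equation}\label{e_close}
\beta^2\sum_i\E\|r_i-\hat r_i\|^2\lesssim\Sigma+\E S .
\end{equation}

Let $m_i(X^n,K):=P_{Z_i|X^n,K}$. Since $K'$ is independent of $Z^n$ given $(X^n,K)$, exchangeability gives
\begin{align}
\E\|e_{Z_i}-\hat r_i\|^2-\E\|e_{Z_i}-r_i\|^2
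&=2\,\E\langle m_i(X^n,K),r_i-\hat r_i\rangle\nonumber\\
&=\E\langle m_i(X^n,K)-m_i(X^n,K'),r_i-\hat r_i\rangle.\label{e_excess}
\end{align}
The map $s\mapsto Q^s_{Z|X}(\cdot|x)$ is Lipschitz by \eqref{e_tilt}. So \eqref{e_givenX} and Jensen's inequality give
\[
\E\|m_i(X^n,K)-Q^{r_i}_{Z|X}(\cdot|X_i)\|^2\lesssim\E\|s_i-r_i\|^2,
\]
and the same bound holds with $(K',\hat r_i)$ in place of $(K,r_i)$ on the left. Hence \eqref{e_excess} is $O(\E\|r_i-\hat r_i\|^2+\E\|s_i-r_i\|^2)$.

Now compare $K$ with $K'$ in \eqref{e_rd}, noting that $P_{Z_i|K'}$ estimates $e_{Z_i}$ at least as well as $\hat r_i$ does. By \eqref{e_rate}, \eqref{e_close} and Lemma~\ref{lem_Na},
\[
I(K;Z^n|X^n)=I(K;Z^n)-I(K;X^n)\lesssim\Sigma+L(\Sigma+\E S+\E N_s)\lesssim L(\Delta+\E S).
\]
Since $\D(Y^n)\le S$, averaging over $V$ completes the proof.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop_reg}(a)}\label{app_a}
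Both $\Phi(r)$ and $f(r)+\mu D(r\|\nu)$ are smooth functions, with bounded derivatives, of the linear forms
\[
b_r(x),\qquad b_r(y),\qquad\sum_zr(z)B(z|x)B(z|x')/\nu(z)^2 .
\]
The coefficients of these forms are $\asymp1$ and equal $1+O(\beta)$. So the $j$th derivatives of both functions along the simplex are $O_j(\beta^j)$. Since $\Phi(\nu)=0$, we can write
\begin{equation}\label{e_Psi}
\Phi=\ell_0+\beta^2\Psi,
\end{equation}
where $\ell_0$ is linear of norm $O(\beta)$, $\Psi$ and its derivatives of each order are bounded, and both take values in $p^\perp$.

Put $t:=\mu/\beta^2\le t_0$, and let $\psi(r)$ be $I(X;Z)-(1-\mu)I(Y;Z)$ under $Q^r$. Then
\[
g(r)=\sum_zr(z)g(e_z)+\psi(r)-\mu H(r).
\]
By contraction and \eqref{e_sep}, $\psi(r)\gtrsim I(Y;Z)\gtrsim\beta^2\epsilon(r)$. Also $H(r)\lesssim\epsilon(r)\log(e/\epsilon(r))$. So for small $t_0$,
\[
g(r)\gtrsim\beta^2\epsilon(r)\qquad\text{whenever }\epsilon(r)\ge t^2 .
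\]
In each corner $\{r\colon r(k)\ge1-t^2\}$, the Hessian of $-\mu H$ is $\gtrsim\mu/t^2=\beta^2/t$, while that of $\psi$ is $O(\beta^2)$. Thus $g$ is strongly convex there, with modulus $\gtrsim\beta^2/t$.

Hence all zeros of $g$ lie in the corners, at most one in each. Since $\nu\ge1/\Gamma$ is an average of zeros, each corner contains exactly one zero $r^{(k)}$. If $k$ is a most likely letter of $r$, the two lower bounds combine to give
\begin{equation}\label{e_well}
\beta^2\|r-r^{(k)}\|^2\lesssim(\epsilon(r)+t)\,g(r).
\end{equation}

The map $r\mapsto Q^r_Y$ is $O(\beta)$-Lipschitz, and by \eqref{e_sep} it separates distinct zeros by $\gtrsim\beta$. So (R1) follows from \eqref{e_well} and the triangle inequality.

For (R2), let $\ell_1$ be the linear map that agrees with $\Psi$ at the zeros. It takes values in $p^\perp$, and it has bounded norm because $r^{(k)}=e_k+O(t^2)$. With $\ell:=\ell_0+\beta^2\ell_1$, \eqref{e_well} gives
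\[
\|\Phi(r)-\ell(r)\|^2\lesssim\beta^4\|r-r^{(k)}\|^2\lesssim(\beta^2\epsilon(r)+\mu)\,g(r).
\]

\section{Proof of Proposition~\ref{prop_reg}(b)}\label{app_b}
By part (a) we may assume $t:=\mu/\beta^2\in[t_0,t_1]$. Constants may now depend on $t_1$. Put $d:=|\Z|$.

\emph{Reduction to one variable.} Since $B$ has rank two, we can write $B(z|x)/\nu(z)=1+\beta\phi(x)m_z$ with $\max|m_z|=1$, $\phi=O(1)$ and $\E_Q\phi(X)=0$. By \eqref{e_sep}, $|m_z-m_{z'}|\gtrsim1$ for $z\ne z'$, and $\E_Q\phi(X)^2\gtrsim1$. With $m(r):=\sum_zr(z)m_z$, it also gives
\begin{equation}\label{e_msep}
\|Q^r_Y-Q^s_Y\|\gtrsim\beta\,|m(r)-m(s)|.
\end{equation}
Let $\bar\phi(Y):=\E_Q[\phi(X)|Y]$ and $\varphi(u):=(1+u)\log(1+u)$. Then $f(r)=\beta^2F(m(r))-\mu D(r\|\nu)$, where
\[
F(m):=\beta^{-2}\E_Q\bigl[\varphi(\beta m\phi(X))-(1-\mu)\varphi(\beta m\bar\phi(Y))\bigr]=\tfrac12\kappa_0m^2+O(\beta).
\]
For small $\beta$, the function $F$ is analytic and this expansion is uniform on the complex disc $|m|\le4$. Here $1\gtrsim\kappa_0\ge\E_Q\operatorname{Var}(\phi(X)|Y)\gtrsim1$. Hence $F''\asymp1$ on $[-2,2]$.

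For $m\in[-2,2]$ define a number $G(m)$ and a law $\pi_m$ by
\[
(1-G(m))\,\pi_m(z)=\nu(z)\exp\Bigl(\frac{F(m)+F'(m)(m_z-m)}t-\frac{\omega(z)}\mu\Bigr).
\]
For every law $r$,
\[
D(r\|\pi_m)-\log(1-G(m))=\frac{g(r)}\mu+\frac{F(m(r))-F(m)-F'(m)(m(r)-m)}t .
\]
Taking $r=\pi_m$ shows that $G\ge0$ on $[-2,2]$. Taking $m=m(r)$ shows that
\begin{equation}\label{e_gG}
g(r)/\mu\ge\tfrac12\|r-\pi_{m(r)}\|^2+G(m(r)).
\end{equation}
From $G(0)\ge0$ we get $\omega/\mu\ge-O(1)$. Also $\langle\omega,\nu\rangle\le\max f\lesssim\mu$. Thus $\omega/\mu=O(1)$, and $m\mapsto\pi_m$ has bounded derivatives of each order. Now (R1) follows from \eqref{e_msep}, \eqref{e_gG} and $\beta^2\asymp\mu$.

\emph{The zeros of $G$.} We claim that for small $\beta$ there are nodes $x_1,\dots,x_d\in[-2,2]$, possibly repeated, such that
\begin{equation}\label{e_nodes}
G(m)\gtrsim\prod_{j=1}^d(m-x_j)^2\qquad(|m|\le1).
\end{equation}
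It suffices to show that every sequence of instances with $\beta\to0$ has a subsequence on which \eqref{e_nodes} holds with one constant. Along a subsequence, $G$ converges uniformly on $|m|\le3$ to a function
\[
G_0(m)=1-\sum_zc_ze^{\tau(m_zm-m^2/2)},\qquad\tau>0 .
\]
Apply the operator $\prod_z(\partial_m-\tau m_z)^2$ to $e^{\tau m^2/2}G_0(m)$. The result is $\E[e^{m\xi}\prod_z(\xi-\tau m_z)^2]$ with $\xi\sim N(0,\tau)$, which is positive for real $m$. By Rolle's theorem, $G_0$ has at most $2d$ real zeros, counted with multiplicity.

Choose a thin rectangle around $[-1,1]$, symmetric about the real axis and contained in $|m|<2$, such that $G_0$ has only real zeros inside it and none on its boundary. By Hurwitz's theorem, $G$ eventually has at most $2d$ zeros $\zeta_j$ inside. The minimum modulus principle, applied to $G(m)/\prod_j(m-\zeta_j)$, gives $|G(m)|\ge c\prod_j|m-\zeta_j|$ there, with $c>0$ fixed along the subsequence. Nonreal zeros come in conjugate pairs, and real zeros have even multiplicity since $G\ge0$. Take the real part of each pair as a node, and add nodes at $0$ if there are fewer than $d$. This proves \eqref{e_nodes}. By \eqref{e_gG}, every zero of $g$ is one of the $d$ laws $\pi_{x_j}$.

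\emph{Interpolation.} A nonzero combination of the $d$ functions $m\mapsto\pi_m(z)$ has at most $d-1$ zeros in $[-2,2]$, counted with multiplicity. Indeed, up to a positive factor it is an exponential sum in $F'(m)/t$ with distinct exponents $m_z$. So the matrix of divided differences of these functions at any $d$ nodes is invertible. This also holds for all limits with $\beta\to0$, so by compactness the inverse is bounded for small $\beta$.

Hence there is a bounded linear map $\ell_1$ into $p^\perp$ such that $\Psi(\pi_m)-\ell_1(\pi_m)$ vanishes at $x_1,\dots,x_d$ with multiplicity, where $\Psi$ is from \eqref{e_Psi}. By the remainder formula for Hermite interpolation, this difference is $O(\prod_j|m-x_j|)$. With $\ell:=\ell_0+\beta^2\ell_1$, \eqref{e_gG} and \eqref{e_nodes} give
\[
\|\Phi(r)-\ell(r)\|^2\lesssim\beta^4\bigl(\|r-\pi_{m(r)}\|^2+G(m(r))\bigr)\lesssim\beta^4g(r)/\mu\lesssim\mu\,g(r).
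\]
This is (R2).

\section{Proof of the Claims in Example~\ref{ex_bsc}}\label{app_bsc}
Consider the slopes $\mu\le\mu_1$ in the proof of Theorems~\ref{thm_high} and~\ref{thm_weak}. The optimal input is unique, hence uniform by symmetry. The posteriors of a maximizer and of its mirror image are all zeros of $g$, and $g$ has at most two zeros. So the posteriors are $(q,1-q)$ and $(1-q,q)$ for some $q\in(0,\frac12]$. In other words, $\hat Z$ is equivalent to the output of a binary symmetric channel with crossover probability $q$.

For this test channel, $I(\hat Z;Z|Y)$ and $I(X;Y,\hat Z)$ are the two expressions in the example. The first decreases strictly from $\Rc$ to $0$ as $q$ runs from $0$ to $\frac12$. Every $R_0\in[R^*,\Rc)$ belongs to some $\mathcal I_\mu$, so the formula holds up to the value $q_0$ corresponding to $R^*$. At $q=0$ it reads $C(H(Z|Y))=C(\infty)$. When Theorem~\ref{thm_weak} applies, $R^*=0$ and $q_0=\frac12$.

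\end{document}
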